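\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{palatino}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\P{\mathcal{P}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Convex symplectic domains in $\R^4$ and Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every hypersurface of contact type in the standard symplectic $\R^4$ or $\CP^2$ bounds a domain that can be deformed to a Stein domain. This proves a conjecture of Breen, Roy, and Wang and answers a question of Mark and Tosun. More generally, every Liouville domain in a closed symplectic $4$--manifold with $c_1\cdot[\omega]>0$ is Liouville homotopic to a Weinstein domain, and every minimal strong filling of a contact $3$--manifold with a uniruled cap can be deformed to a Stein filling. As an application, the complement of any smooth symplectic curve in $\CP^2$ has cyclic fundamental group. The proofs rest on a solution of the Levi problem for tame almost complex structures.
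\end{abstract}

\maketitle

\section{Introduction}

A contact $3$--manifold can be a convex boundary in several senses. In increasing order of strength it may have a weak, a strong, a Liouville, or a Stein filling, and these notions are all different \cite{Eliashberg:torus, Ghiggini, Bowden}. The last step is the least understood. A Stein domain is built from handles of index at most two, and can be studied with Legendrian diagrams and Lefschetz fibrations. A general Liouville domain has no such description, and McDuff \cite{McDuff} showed that it need not even have connected boundary. One would like to know whether convex domains that are not Stein can already be found inside the simplest symplectic manifolds.

We will show that they cannot be found in $\R^4$ or in $\CP^2$. The same argument applies to a large class of fillings, and it requires no knowledge of the contact manifold on the boundary.

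We first fix terminology. A {\em domain} is a compact connected $4$--dimensional submanifold with non-empty smooth boundary. Let $(W,\omega)$ be a compact connected symplectic $4$--manifold and $\xi$ a positive cooriented contact structure on $\partial W$. Then $W$ is a {\em weak} filling if $\omega|_\xi>0$. It is a {\em strong} filling if, near $\partial W$, the form $\omega$ has a primitive restricting to a contact form for $\xi$, and a {\em Liouville} filling if this primitive is defined on all of $W$. A filling is {\em minimal} if it contains no symplectic sphere of square $-1$. We say a filling {\em can be deformed to a Stein filling} if it is joined to one by a path of fillings of the same kind on the same manifold. The contact structures along such a path are isotopic. For a Liouville filling this is the same as being Liouville homotopic to a Weinstein domain \cite{CE}.

\subsection{Hypersurfaces of contact type}

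In \cite{ET}, Etnyre and Tosun study when a smooth embedding of a $3$--manifold in $\R^4$ can be improved to an embedding as the boundary of a convex symplectic domain, or of a Stein domain. They show that this is impossible for $L(p,q)\#L(p,p-q)$ with $p>1$. Their proof begins by turning a symplectic filling into a Stein filling. This uses a theorem of Wendl \cite{Wendl}, which applies because the contact structures involved are planar. Mark and Tosun \cite{MT:contact} later showed that no non-trivial Brieskorn homology sphere is a hypersurface of contact type in $\R^4$. They also asked whether the convex side of a hypersurface of contact type in $\CP^2$ must be Weinstein \cite[Question~1.9]{MT:Weinstein}. More recently, Breen, Roy, and Wang conjectured that every hypersurface of contact type in $\R^4$ is Stein fillable \cite[Conjecture~1.7]{BRW}. Our first result settles both problems.

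\begin{theorem}\label{main1}
Let $Y$ be a closed connected hypersurface of contact type in $(\R^4,\omega_{std})$ or in $\CP^2$, let $\xi$ be the induced contact structure, and let $W$ be the domain on the convex side of $Y$. Then $W$ can be deformed to a Stein filling of $(Y,\xi)$. If $W$ is a Liouville domain, then it is Liouville homotopic to a Weinstein domain.
\end{theorem}

\begin{remark}
The closest earlier result is in \cite{BRW}, where it is shown that Lagrangian slice knots are regularly slice, so that contact $(+1)$ surgeries on them are Stein fillable. These surgeries bound exteriors of Lagrangian disks in $B^4$, see \cite{CET}, and hence are particular hypersurfaces of contact type in $\R^4$.
\end{remark}

It follows that the symplectic improvement of an embedding always implies the Stein one.

\begin{corollary}\label{cor1}
Every closed connected hypersurface $Y$ of contact type in $\R^4=\C^2$ is smoothly isotopic to the boundary of a Stein domain in $\C^2$. If $Y$ is an integral, respectively rational, homology sphere, then this domain is acyclic, respectively rationally acyclic. If $Y=Y_1\#Y_2$, then each $Y_i$ bounds a Stein domain in $\C^2$.
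\end{corollary}

A lens space $L(p,q)$ with $p>1$ does not embed in $\R^4$ \cite{Hantzsche}. So the last statement contains the non-embedding results in \cite[Theorem~9 and Remark~10]{ET}.

\subsection{Symplectic fillings}

Theorem~\ref{main1} comes from a general criterion. For a closed surface $D$ in a symplectic $4$--manifold $X$ we write $c_1(D)$ for $\langle c_1(X),[D]\rangle$.

\begin{theorem}\label{main2}
Let $(X,\omega)$ be a closed connected symplectic $4$--manifold, and $D\subset X$ a closed connected symplectic surface with $D\cdot D>0$ and $c_1(D)>0$. If a domain $W\subset X\setminus D$ is a minimal weak, strong, or Liouville filling of its boundary, then it can be deformed to a Stein filling.
\end{theorem}

The surface $D$ can often be dispensed with. A {\em cap} for $(Y,\xi)$ is a compact symplectic manifold $(P,\omega)$ with $\partial P=-Y$, together with a primitive $\lambda$ of $\omega$ near $\partial P$ that restricts to a contact form for $\xi$. The pair $(\omega,\lambda)$ defines a class $[\omega,\lambda]\in H^2(P,\partial P;\R)$. Following Li, Mak, and Yasui \cite{LMY}, the cap is {\em uniruled} if $c_1(P)\cdot[\omega,\lambda]>0$.

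\begin{theorem}\label{main3}
If a closed connected contact $3$--manifold has a uniruled cap, then each of its minimal strong fillings can be deformed to a Stein filling. Moreover, every Liouville domain in a closed connected symplectic $4$--manifold $(X,\omega)$ with $c_1(X)\cdot[\omega]>0$ is Liouville homotopic to a Weinstein domain.
\end{theorem}

\begin{example}
Planar contact manifolds have uniruled caps \cite{LMY}. So Theorem~\ref{main3} extends Wendl's theorem that their minimal strong fillings are Stein \cite{Wendl}, although we do not obtain his Lefschetz fibrations. For examples of arbitrary genus, take the Boothby--Wang contact structure on the circle bundle of Euler number $-e$ over a surface of genus $g$, with $e>0$ and $e\geq 2g-1$. It is capped by a disk bundle whose zero section has square $e$ and $c_1=e+2-2g>0$. Thus all of its minimal strong fillings can be deformed to Stein fillings.
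\end{example}

Theorem~\ref{main2} also gives a symplectic version of the Lefschetz hyperplane theorem for plane curves. For degree $d\leq 17$ the following is a consequence of the work of Siebert and Tian on the symplectic isotopy problem \cite{ST}. Our proof does not use an isotopy to a complex curve.

\begin{corollary}\label{cor2}
Let $C\subset \CP^2$ be a closed embedded symplectic surface of degree $d$. The complement of a standard neighborhood of $C$ can be deformed to a Stein domain, and $\pi_1(\CP^2\setminus C)\cong\Z/d$.
\end{corollary}

Two results of independent interest go into these theorems. The first is an almost complex solution of the Levi problem. For integrable $J$ it is a classical theorem of Grauert \cite{Grauert}, and $D$ is not needed.

\begin{theorem}\label{levi}
Let $X$ and $D$ be as in Theorem~\ref{main2}. Let $W\subset X\setminus D$ be a domain, and $J$ an $\omega$--tame almost complex structure on $W$ for which $\partial W$ is strictly pseudoconvex. If $W$ contains no closed non-constant $J$--holomorphic curve, then there is a strictly plurisubharmonic Morse function on $W$ having $\partial W$ as its regular maximal level set.
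\end{theorem}

The second produces the surface $D$. Compare the Donaldson caps of \cite{LMY}, and \cite{MT:Weinstein} for complements of Weinstein domains.

\begin{proposition}\label{divisor}
Let $(X,\omega)$ be a closed symplectic $4$--manifold that is the union of a strong filling and a cap $P$ along their common boundary. Then the interior of $P$ contains a closed connected symplectic surface $D$ with $D\cdot D>0$. If $P$ is uniruled, we can also arrange that $c_1(D)>0$.
\end{proposition}

\begin{remark}
The hypothesis $c_1(D)>0$ cannot be removed from Theorem~\ref{main2}. To see this, cap off McDuff's domain with disconnected boundary and apply Proposition~\ref{divisor}. We also do not claim that, for two nested domains, the cobordism between their boundaries is Weinstein.
\end{remark}

Here is the idea behind Theorem~\ref{levi}. The obstruction to finding a strictly plurisubharmonic function on $W$ is a compact set $K\subset W$, called the core. This set and its local maximum property are borrowed from several complex variables, where they were studied by Slodkowski and Tomassini \cite{SlT} and by Harz, Shcherbina, and Tomassini \cite{HST}. In the spirit of the classical continuity principle, we show that a holomorphic curve that misses $K$ cannot be deformed to one that meets $K$. On the other hand we show that $D$ can be deformed so as to pass through any given point of $K$. Hence $K$ is empty. The deformation of $D$ comes from a count of curves in which, as in Taubes' Gromov invariant \cite{Taubes}, some of the constraints are modeled on loops. Placing all but one of the constraints on $D$ itself is what keeps the count inside the component of $D$ in the moduli space.

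\section{Plurisubharmonic functions}\label{sec:psh}

All functions and almost complex structures will be smooth. For a function $u$ on an almost complex $4$--manifold set
\[
\lambda_u=-du\circ J \qquad\text{and}\qquad L_u(v)=d\lambda_u(v,Jv).
\]
Recall that $u$ is {\em plurisubharmonic} if the quadratic form $L_u$ is positive semidefinite, and {\em strictly} so where $L_u$ is positive definite. For $F\colon\R\to\R$ we have
\begin{equation}\label{chain}
L_{F(u)}(v)=F'(u)L_u(v)+F''(u)\bigl(du(v)^2+du(Jv)^2\bigr).
\end{equation}
Where $du\neq 0$, let $\xi_u=\ker du\cap\ker\lambda_u$ be the complex line tangent to the level set. By \eqref{chain}, if $du\ne0$ and $L_u$ is positive on $\xi_u$ along a compact set, then $e^{Cu}$ is strictly plurisubharmonic on that set for large $C$. We fix a smooth convex function $\theta\colon\R\to\R$ that vanishes on $(-\infty,0]$ and has $\theta'>0$ on $(0,\infty)$.

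For the rest of this section $(W,J)$ is compact with strictly pseudoconvex boundary. This means that $L_r$ is positive on $\xi_r$ along $\partial W$, where $r$ is a defining function for $\partial W$ that is negative in the interior. For large $C$ and small $\delta>0$, the function $\rho=e^{Cr}-1$ is strictly plurisubharmonic and has no critical points on a collar $\{-2\delta\leq\rho\leq0\}$. Extending $\theta(\rho+\delta)$ by zero gives a plurisubharmonic function $\rho_0$ on $W$, which is strictly plurisubharmonic where $\rho>-\delta$.

The {\em core} of $(W,J)$ is the set $K$ of points at which no plurisubharmonic function $W\to\R$ is strictly plurisubharmonic. It is closed, and the function $\rho_0$ shows that it lies in the interior of $W$. By taking finite sums, for any compact set $E\subset W\setminus K$ we can find a plurisubharmonic function on $W$ that is strictly plurisubharmonic on $E$.

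\begin{lemma}\label{empty}
If $K$ is empty, then there is a strictly plurisubharmonic Morse function on $W$ having $\partial W$ as its regular maximal level set.
\end{lemma}

\begin{proof}
There is a strictly plurisubharmonic function $\psi$ on $W$. Let $\beta$ be a function that vanishes near $\partial W$ and equals $1$ outside $\{\rho>-\delta/4\}$, and put $\phi=\rho_0+\epsilon\beta\psi$. Off the compact set $\{-\delta/2\leq\rho\leq0\}$ this is strictly plurisubharmonic for every $\epsilon>0$, and on that set it is so for small $\epsilon$. For small $\epsilon$ the boundary is its regular maximal level set. A $C^2$--small perturbation in the interior makes $\phi$ Morse.
\end{proof}

Next we prove the local maximum property of the core. The argument is the one used in the integrable case \cite{SlT, HST}.

\begin{lemma}\label{localmax}
Let $B$ be a closed ball in the interior of $W$, let $x\in K$ be an interior point of $B$, and let $h$ be strictly plurisubharmonic on $B$. Then $h(y)\geq h(x)$ for some $y\in K\cap\partial B$.
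\end{lemma}

\begin{proof}
Suppose not. After adding a constant we have $h(x)>0$ and $h<0$ on $K\cap\partial B$. Then $K\cap B\cap\{h\geq0\}$ is a compact subset of the interior of $B$. Choose a function $\beta$ that is supported in the interior of $B$ and equals $1$ near this subset, and extend $v=\beta\,\theta(h)$ by zero to $W$. Near each point of $K$ the function $v$ either vanishes or equals $\theta(h)$. So $v$ is plurisubharmonic outside some compact set $E\subset W\setminus K$, and it is strictly plurisubharmonic at $x$. Let $u$ be plurisubharmonic on $W$ and strictly so on $E$. For large $C$ the function $v+Cu$ is plurisubharmonic on $W$ and strictly so at $x$. This contradicts $x\in K$.
\end{proof}

In the absence of holomorphic functions, we will test $K$ against local foliations by holomorphic curves.

\begin{lemma}\label{flat}
Let $U$ be a neighborhood of a point $x\in K$, and let $\pi\colon U\to Q$ be a submersion to a surface whose fibers are $J$--holomorphic curves. If $b\colon Q\to\R$ has $db\neq0$ at $\pi(x)$, then the restriction of $b\circ\pi$ to $K$ does not have a strict local maximum at $x$.
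\end{lemma}

\begin{proof}
Suppose it does, and write $s=b\circ\pi$. We may assume $ds\neq0$ on $U$. For a function $u$ consider the $4$--form
\[
\Theta(u)=du\wedge\lambda_u\wedge d\lambda_u .
\]
Evaluate it on a basis $(n,Jn,v,Jv)$ with $v\in\xi_u$. This shows that, where $du\neq0$, the form $\Theta(u)$ is positive for the complex orientation if and only if $L_u$ is positive on $\xi_u$.

The line $\xi_s$ is tangent to the fibers of $\pi$. Since $\lambda_s$ restricts to zero on each fiber, so does $d\lambda_s$, and hence $\Theta(s)=0$. Let $f$ be the square of the distance to $x$ in some local coordinates. Then $df=0$ at $x$, so $L_f(v)=\operatorname{Hess}f(v,v)+\operatorname{Hess}f(Jv,Jv)$ is positive definite there. Expand
\[
\Theta(s+\epsilon f)=\epsilon\Theta_1+\epsilon^2\Theta_2+\epsilon^3\Theta_3 .
\]
At $x$ both $df$ and $\lambda_f$ vanish, so $\Theta_1=ds\wedge\lambda_s\wedge d\lambda_f>0$ at $x$. Choose a closed ball $B$ about $x$ so small that $\Theta_1>0$ on $B$ and $s<s(x)$ on $K\cap\partial B$. For small $\epsilon>0$ the function $u=s+\epsilon f$ has $\Theta(u)>0$ on $B$, and $u<u(x)$ on $K\cap\partial B$. For large $C$ the function $e^{Cu}$ now contradicts Lemma~\ref{localmax}.
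\end{proof}

\section{Holomorphic curves}\label{sec:curves}

In this section we prove Theorem~\ref{levi}. By a {\em curve} we mean a non-constant $J$--holomorphic map of a closed connected Riemann surface to $X$, up to reparametrization, where $J$ is $\omega$--tame. It is {\em simple} if it is not multiply covered, and its {\em genus} is the genus of its domain. Besides Gromov compactness we need the following standard facts, see \cite{MS:book, Wendl:book}.

\begin{enumerate}
\item[(a)] Distinct simple curves intersect positively. A simple curve $C$ of genus $h$ satisfies $C\cdot C\geq c_1(C)+2h-2$, with equality if and only if it is embedded.

\item[(b)] (Automatic transversality \cite{HLS}.) For any $J$, the space of embedded curves in a class $A$ with $c_1(A)\geq1$ is a smooth manifold. Its tangent space at $C$ is the kernel of a Cauchy--Riemann operator on the normal bundle $\nu C$. If $x_1,\ldots,x_m\in C$ are distinct and $m<c_1(A)$, then evaluation maps this tangent space onto $\bigoplus_i\nu_{x_i}C$.

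\item[(c)] Let $V\subset X$ be open and let $f\colon S\to X^m$ be a smooth map from a manifold. Consider tuples $(C_1,\ldots,C_n)$ of distinct simple curves of genera $h_i$, each meeting $V$, with a total of $m$ distinct marked points, together with a point $y\in S$ such that the marked points map to $f(y)$. If $J$ is generic among the tame structures that agree with a given one outside $V$, these objects form a manifold of dimension
\[
2\sum_{i=1}^n\bigl(c_1(C_i)+h_i-1\bigr)+\dim S-2m .
\]
In particular $c_1(C)+h-1\geq0$ for each simple curve $C$ of genus $h$ that meets $V$.
\end{enumerate}

The existence of $D$ implies that $b_2^+(X)=1$. Indeed, a closed symplectic $4$--manifold containing a connected symplectic surface with $c_1\geq1$, other than an exceptional sphere, is a blow-up of a rational or ruled surface \cite[Corollary~1.5]{MS:survey}. This has the following consequence.

\begin{lemma}\label{exceptional}
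Let $C$ be a simple curve of genus $h$ that is disjoint from $D$ and has $c_1(C)+h-1\geq0$. Then $C$ is an embedded sphere with $C\cdot C=-1$ and $c_1(C)=1$.
\end{lemma}

\begin{proof}
The class of $C$ is non-zero in real homology, and is orthogonal to a class of positive square. Since $b_2^+(X)=1$ we have $C\cdot C<0$. By (a),
\[
-1\geq C\cdot C\geq c_1(C)+2h-2\geq h-1 .
\]
Thus $h=0$ and all the inequalities are equalities.
\end{proof}

We now arrange a convenient setting. Choose a complex structure on $D$ and make the symplectic normal bundle into a holomorphic line bundle $\N$. Identify a closed tubular neighborhood $N$ of $D$ with a disk bundle in $\N$. If $N$ is small, then it is disjoint from $W$ and the complex structure it inherits from $\N$ is $\omega$--tame.

We may assume that $c_1(D)\geq3$. To see this, choose a smooth section $\tau$ of $\N^{\otimes3}$ that is holomorphic near its zeros and has only simple zeros. For small $\epsilon>0$ the surface $\{w\in N: w^{\otimes3}=\epsilon\tau\}$ is symplectic: it is a complex curve near the zeros of $\tau$, and is $C^1$--close to the zero section elsewhere. It is connected because it is totally branched over the zeros of $\tau$, and it represents $3[D]$. We replace $D$ by this surface and choose $\N$ and $N$ anew.

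Let $g$ be the genus of $D$, and put $A=[D]$ and $e=A\cdot A$. Then
\[
c_1(A)=e+2-2g\geq3,\qquad\text{so}\qquad e\geq2g+1 .
\]
Call a tame almost complex structure on $X$ {\em admissible} if it equals the given one on $W$ and the integrable one on $N$. Admissible structures exist, and they can be perturbed freely in the open set $V=X\setminus(W\cup N)$. Notice that the core $K$ of $W$ is the same for all of them. Curves are connected and none lies in $W$, so every curve either lies in $N$ or meets $V$. A curve in $N$ represents a positive multiple of $A$, and if it represents $A$ then it is the graph of a holomorphic section of $\N$.

For an admissible $J$ let $\M$ be the manifold of embedded curves in the class $A$, and let $\M_0$ be the connected component containing $D$.

\begin{lemma}\label{avoid}
For every admissible $J$, the curves in $\M_0$ are disjoint from $K$.
\end{lemma}

\begin{proof}
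Let $\M_K\subset\M_0$ be the closed set of curves that meet $K$. It does not contain $D$. Suppose it is not empty, and work in a coordinate chart around a point of its frontier. Pick a nearby point $c\notin\M_K$ and a point $C\in\M_K$ nearest to $c$. After moving $c$ halfway toward $C$, we may assume $C$ is the only nearest point. Let $b$ be minus the square of the Euclidean distance to $c$. Then $db\neq0$ at $C$, and $b|_{\M_K}$ has a strict local maximum at $C$.

For $x\in C$ let $T_x\subset T_C\M$ be the subspace of normal fields that vanish at $x$. By (b), the curves through $x$ form a submanifold of codimension two whose tangent space at $C$ is $T_x$. If $x\in K$ then this submanifold lies in $\M_K$, and so $db$ vanishes on $T_x$. If $x\neq y$, then $T_x+T_y=T_C\M$ by (b), because $c_1(A)\geq3$. As $db\neq0$, we conclude that $C\cap K$ is a single point $x$.

Choose a small $2$--disk $Q\subset\M_0$ through $C$ whose tangent plane is complementary to $T_x$. Then $b|_Q$ has non-zero differential at $C$. Evaluation at $x$ is an isomorphism $T_CQ\to\nu_xC$, so by the inverse function theorem the curves in $Q$ foliate a neighborhood $U$ of $x$. Let $\pi\colon U\to Q$ send each point to its leaf. If $y\in K\cap U$, then $\pi(y)\in\M_K$. Hence $b(\pi(y))\leq b(C)$, and equality forces $y\in C\cap K=\{x\}$. So $b\circ\pi$ restricted to $K$ has a strict local maximum at $x$, contradicting Lemma~\ref{flat}.
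\end{proof}

It remains to move $D$ to a prescribed point. When $g=0$ one could use the pencil of curves through $e$ fixed points of $D$. For $g>0$ there are too few curves for this, and we let the $e$ points vary in a $2g$--dimensional cycle. Since $e\geq2g-1$, the Abel--Jacobi map $\mu\colon\Sym^eD\to\Pic^eD$ is a submersion. Its fiber over $\N$ is the linear system $|\N|$, which has real codimension $2g$. Fix a point $q\in D$.

\begin{lemma}\label{cycle}
There is a closed $2g$--manifold $Z$ and a smooth map $\zeta\colon Z\to\Sym^eD$ with the following properties. Each $\zeta(z)$ consists of $e$ distinct points different from $q$, the map $\zeta$ is transverse to $|\N|$, and $\zeta^{-1}(|\N|)$ has an odd number of points.
\end{lemma}

\begin{proof}
Choose disjoint open one-holed tori $T_1,\ldots,T_g$ in $D\setminus\{q\}$, and $e-2g$ distinct points of $D\setminus\{q\}$ outside them. If $g=0$ we take $Z$ to be a point, mapping to the sum of these points. Otherwise let $a_i,b_i\subset T_i$ be simple closed curves that meet transversely once.

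The diagonal $\Delta_i$ is a connected, properly embedded, smooth complex curve in $\Sym^2T_i$, given locally by $(x-y)^2=0$. The torus $a_i\times b_i\to\Sym^2T_i$ meets $\Delta_i$ only at the crossing of $a_i$ and $b_i$, where the local intersection number is $\pm2$. In the exact sequence
\[
H_2(\Sym^2T_i\setminus\Delta_i;\Z/2)\to H_2(\Sym^2T_i;\Z/2)\to H_0(\Delta_i;\Z/2)
\]
the second map is the intersection number with $\Delta_i$. So the torus is homologous mod $2$ to a smooth map of a closed, possibly non-orientable, surface $Z_i$ into $\Sym^2T_i\setminus\Delta_i$.

Let $Z=Z_1\times\cdots\times Z_g$, and let $\zeta$ be the sum of these $g$ maps and the $e-2g$ fixed points. Then $\zeta$ is homologous mod $2$ to the corresponding map of the torus $\prod_i(a_i\times b_i)$. The latter, followed by $\mu$, is a map between tori that is an isomorphism on first homology, and so has degree $\pm1$. Thus $\mu\circ\zeta$ has odd degree. A small perturbation makes $\zeta$ transverse to $|\N|$ and preserves the other properties.
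\end{proof}

\begin{lemma}\label{cover}
For every $p\in X\setminus D$ there is an admissible $J$ such that some curve in $\M_0$ passes through $p$.
\end{lemma}

\begin{proof}
Choose a smooth path $\gamma\colon[0,1]\to X$ from $q$ to $p$ with $\gamma(t)\notin D$ for $t>0$. Consider
\[
\P=\{(C,z,t)\in\M\times Z\times(0,1]\ :\ \zeta(z)\subset C\ \text{ and }\ \gamma(t)\in C\}.
\]
Ordering the points of $\zeta(z)$ gives a finite cover $\widetilde Z$ of $Z$ and a map $\widetilde Z\times(0,1]\to X^{e+1}$. We choose an admissible $J$ that is generic in the sense of (c) for this map, for its restriction to $t=1$, and for $m=0$.

We first check that $\P$ is a $1$--manifold with boundary at $t=1$. Near curves that meet $V$ this follows from (c), since
\[
2\bigl(c_1(A)+g-1\bigr)+(2g+1)-2(e+1)=1 .
\]
To treat curves in $N$, write $\zeta^{-1}(|\N|)=\{z_1,\ldots,z_\ell\}$ and let $\sigma_j\in H^0(\N)$ have divisor $\zeta(z_j)$. If $(C,z,t)\in\P$ and $C\subset N$, then $z=z_j$ and $C$ is the graph of $c\sigma_j$ for some $j$ and some $c\in\C\setminus\{0\}$. Here $T_C\M=H^0(\N)$. Because $\zeta$ is transverse to $|\N|$, the condition $\zeta(z)\subset C$ is cut out transversely, and its solution space has tangent space $\C\sigma_j$. The section $\sigma_j$ does not vanish at the point of $D$ below $\gamma(t)$, as $\gamma(t)\notin D$. So the condition $\gamma(t)\in C$ is cut out transversely by varying $c$, even with $t$ held fixed.

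Next we show that $\P\cap\{t\geq\epsilon\}$ is compact for each $\epsilon>0$. A sequence in this set has a subsequence along which $z$ and $t$ converge and the curves converge to a stable curve of arithmetic genus $g$. The limit determines a cycle $\sum_{i=1}^nm_iC_i$ in the class $A$ that contains $\zeta(z)$ and $\gamma(t)$. Here the $C_i$ are distinct simple curves, and their genera $h_i$ satisfy $\sum h_i\leq g$. If some $C_i$ lies in $N$, then it has area at least $\omega(A)$. In that case it is the whole cycle, and is the graph of a section.

Otherwise every $C_i$ meets $V$, and in particular differs from $D$. The cycle has intersection number $e$ with $D$ and contains $e$ distinct points of $D$. So $m_i=1$ whenever $C_i$ meets $D$. If $C_i$ misses $D$, then $c_1(C_i)=1$ by (c) and Lemma~\ref{exceptional}. It follows that $\sum c_1(C_i)\leq c_1(A)$. Mark a point over each of the $e+1$ constraints. By (c), the tuple $(C_1,\ldots,C_n)$ then belongs to a manifold of dimension at most
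\[
2\Bigl(c_1(A)+\sum h_i-n\Bigr)+(2g+1)-2(e+1)=3-2n-2\Bigl(g-\sum h_i\Bigr).
\]
This must be non-negative, so $n=1$ and $h_1=g$. Since $e>0$ the curve $C_1$ meets $D$, and so $m_1=1$. It is embedded by (a).

In both cases the limit has a component of genus $g$ that is embedded and represents $A$. Any other components would form trees of constant spheres, which stability rules out. So the subsequence converges in $\P$, proving compactness.

Finally, consider a sequence in $\P$ with $t\to0$. Any limit cycle contains $\zeta(z)$, for some $z$, and also $q$. These are $e+1$ distinct points of $D$, so by positivity of intersections $D$ is one of the components. Comparing areas, the cycle is exactly $D$. Hence the curves in the sequence eventually lie in $N$. Conversely $\sigma_j(q)\neq0$, so for each small $t$ there is exactly one multiple of $\sigma_j$ whose graph contains $\gamma(t)$, and this graph lies in $N$.

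Thus, for small $\epsilon$, the compact $1$--manifold $\P\cap\{t\geq\epsilon\}$ has exactly $\ell$ boundary points at $t=\epsilon$. The corresponding curves belong to $\M_0$, since scaling joins them to the zero section. As $\ell$ is odd, some arc in $\P$ runs from one of these points to $t=1$. The curve at the other end of this arc lies in $\M_0$ and passes through $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{levi}]
If $p$ were a point of the core $K$, then Lemma~\ref{cover} would give an admissible $J$ and a curve in $\M_0$ through $p$. Lemma~\ref{avoid} says there is no such curve. So $K$ is empty, and the theorem follows from Lemma~\ref{empty}.
\end{proof}

\section{Symplectic surfaces in caps}\label{sec:caps}

We turn to Proposition~\ref{divisor}, which is not needed for Theorem~\ref{main2} or for hypersurfaces in $\R^4$. We use Donaldson's approximately holomorphic sections \cite{Donaldson, Auroux}, together with Mohsen's transversality theorem along a real submanifold \cite{Mohsen}.

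\begin{theorem}[Donaldson, Auroux, Mohsen]\label{dam}
Let $(X,\omega)$ be a closed symplectic manifold with a compatible almost complex structure, let $L$ be a Hermitian line bundle with a connection of curvature $-i\omega$, and let $Y\subset X$ be a closed submanifold. There are constants $C,\eta>0$ such that, for all large $k$, the bundle $L^k$ has a section $s$ satisfying
\[
|s|\leq C,\qquad|\nabla s|\leq C\sqrt k,\qquad|\nabla\nabla s|\leq Ck,\qquad|\bar\partial s|\leq C
\]
and the following transversality conditions. At each point of $X$ where $|s|\leq\eta$, the map $\nabla s\colon TX\to L^k$ has a right inverse of norm at most $(\eta\sqrt k)^{-1}$. At each such point of $Y$, the same is true of $\nabla s|_{TY}$.
\end{theorem}

Norms are taken in the fixed metric defined by $\omega$ and the almost complex structure. One first achieves transversality along $Y$, and then on $X$ by a perturbation small enough to preserve it. The zero set of $s$ will in general enter the filling. We will push it out by subtracting a holomorphic section that grows exponentially in the direction of the filling. This is suggested by Giroux's construction of open books \cite{Giroux}.

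\begin{proof}[Proof of Proposition~\ref{divisor}]
The class $[\omega,\lambda]$ is represented by $\omega-d(\beta\lambda)$, where $\beta$ is a cutoff function equal to $1$ near $\partial P$. Since the boundary is concave, Stokes' theorem gives
\begin{equation}\label{volume}
[\omega]\cdot[\omega,\lambda]=\int_P\omega\wedge\omega+\int_{-\partial P}\lambda\wedge d\lambda>0 .
\end{equation}

Choose a collar $T=Y\times[-\delta,\delta]$ of $\partial P=Y\times\{-\delta\}$ in $P$ on which $\lambda=(1+t)\alpha$, where $\alpha$ is a contact form for $\xi$ with Reeb field $R$. We identify $Y$ with $Y\times\{0\}$. Choose a compatible $J$ that, on $T$, preserves $\xi$ and has $J\partial_t=(1+t)^{-1}R$. Then
\begin{equation}\label{cyl}
\lambda=-dt\circ J\qquad\text{on }T .
\end{equation}

Add to $\omega$ a small closed form vanishing on $T$ to get a symplectic form $\omega'$ for which $[\omega',\lambda]\in H^2(X,T;\R)$ is $2\pi$ times a rational class. Perturb $J$, without changing it on $T$, so that it is compatible with $\omega'$. If the perturbations are small then $J$ is still tamed by $\omega$, and if $P$ is uniruled we still have $c_1(P)\cdot[\omega',\lambda]>0$. Now multiply $\omega'$, $\lambda$, $t$, and $\delta$ by a common positive integer. This preserves \eqref{cyl}, and allows us to assume that $[\omega',\lambda]/2\pi$ is integral. There is then a Hermitian line bundle $L$ with a connection of curvature $-i\omega'$, and a unitary trivialization over $T$ in which the connection is $d-i\lambda$.

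In this trivialization, $\sigma=e^{-kt}$ is a section of $L^k$ over $T$ with
\[
\nabla\sigma=-k(dt+i\lambda)\sigma .
\]
By \eqref{cyl} this is complex linear, so $\bar\partial\sigma=0$. It also vanishes on $\xi$. Let $s$ be given by Theorem~\ref{dam} for $\omega'$, $L$, and $Y$. Let $\chi(t)$ be a cutoff function equal to $1$ for $t\leq\delta/2$ and to $0$ near $t=\delta$, and define a section over $P$ by
\[
s'=s-\chi\sigma .
\]
For large $k$ we have $|\bar\partial s'|\leq C+1$. We claim there is a constant $c>0$ such that, for large $k$, we have $|\nabla s'|\geq c\sqrt k$ at each zero of $s'$. Put $t_k=k^{-1}\log k$. There are no zeros with $t\leq-t_k$, since $|\sigma|\geq k>C$ there. At a zero we have $|s|=|\chi\sigma|$, and there are three cases.

If the zero lies outside $T$ or has $t\geq t_k$, then $|s|\leq1/k$ and $|\nabla(\chi\sigma)|=O(1)$. The claim follows from the transversality of $s$ on $X$.

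If $|t|\leq t_k$ and $|s|\geq\eta/2$, then $|\nabla\sigma|$ is at least a constant multiple of $k$. The claim follows since $|\nabla s|\leq C\sqrt k$.

Suppose that $|t|\leq t_k$ and $|s|\leq\eta/2$. Moving from the zero $(y,t)$ to $(y,0)$ changes $s$ by $O(k^{-1/2}\log k)$ and $\nabla s$ by $O(\log k)$. So $|s|\leq\eta$ at $(y,0)$, and transversality along $Y$ applies there. Choose a unit real linear functional on the fiber of $L^k$ that annihilates $\nabla_Rs$. Its composition with $\nabla s|_{TY}$ has norm at least $\eta\sqrt k$ and vanishes on $R$. Thus the norm of $\nabla s|_\xi$ is at least a constant multiple of $\sqrt k$ at $(y,0)$, and hence also at $(y,t)$. As $\nabla\sigma$ vanishes on $\xi$, the claim follows in this case too.

Therefore $|\bar\partial s'|=O(k^{-1/2})|\partial s'|$ along the zero set $D'$ of $s'$. For large $k$ it follows that $D'$ is a smooth closed surface in the interior of $P$, whose oriented tangent planes are as close as we like to complex lines. Since $\omega$ tames $J$, the surface $D'$ is symplectic for $\omega$ as well as for $\omega'$.

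Along $\partial P$ the section $s'$ is homotopic to the trivializing section through nowhere zero sections. So $D'$ is dual to $\frac{k}{2\pi}[\omega',\lambda]\in H^2(P,\partial P;\R)$. It is non-empty by \eqref{volume}, applied to $\omega'$. Each component $D$ of $D'$ has
\[
D\cdot D=D\cdot D'=\frac{k}{2\pi}\int_D\omega'>0 .
\]
If $P$ is uniruled then $c_1(D')=\frac{k}{2\pi}\,c_1(P)\cdot[\omega',\lambda]>0$, and so $c_1(D)>0$ for some component $D$.
\end{proof}

\section{Stein fillings}

We can now prove the remaining statements from the introduction, beginning with the general criterion.

\begin{proof}[Proof of Theorem~\ref{main2}]
Since $\omega|_\xi>0$, there is a tame $J$ on $X$ that preserves $\xi$ along $\partial W$. We choose it to be generic in the interior of $W$, in the sense of (c). Let $r$ be a defining function for $\partial W$ that is negative in the interior, and let $\alpha$ be a contact form for $\xi$. On $\partial W$ the form $\lambda_r$ has kernel $\xi$, so it equals $f\alpha$ for some function $f$. Tameness gives $dr\wedge\lambda_r\wedge\omega>0$. As $\alpha\wedge\omega>0$ on $\partial W$, we see that $f>0$. So $d\lambda_r|_\xi=f\,d\alpha|_\xi$ is positive, and $\partial W$ is strictly pseudoconvex.

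Suppose $W$ contains a curve, which we may take to be simple. The function $\rho_0$ from Section~\ref{sec:psh} is subharmonic on this curve, hence constant, so the curve lies in the interior of $W$. By (c) and Lemma~\ref{exceptional} it is an embedded sphere of square $-1$, contradicting minimality. Thus Theorem~\ref{levi} applies and gives a strictly plurisubharmonic Morse function $\phi$.

As observed by Eliashberg and Gromov \cite{EG}, such a function defines a Weinstein structure. Indeed, $\omega_\phi=d\lambda_\phi$ tames $J$, so it is symplectic. The Liouville field $v$ defined by $\iota_v\omega_\phi=\lambda_\phi$ satisfies
\[
d\phi(v)=\lambda_\phi(Jv)=\omega_\phi(v,Jv),
\]
and $|v|$ is comparable to $|d\phi|$. So $v$ is gradient-like for $\phi$. On $\partial W$ the form $\lambda_\phi$ is a positive multiple of $\alpha$, by the computation above.

The forms $(1-t)\omega+t\omega_\phi$, for $t\in[0,1]$, all tame $J$. Hence they give a path of weak fillings of $(\partial W,\xi)$. Suppose that $\omega=d\lambda$ near $\partial W$, or on all of $W$, and that $\lambda$ restricts to a contact form for $\xi$. Then $(1-t)\lambda+t\lambda_\phi$ also restricts to a contact form for $\xi$. So in these cases we have a path of strong fillings, or of Liouville fillings. To finish we use Eliashberg's theorem that every Weinstein domain is Weinstein homotopic to one defined by a Stein structure \cite[Theorem~13.5]{CE}.
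\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $W$ be a minimal strong filling and $P$ a uniruled cap. After rescaling $W$ and inserting a piece of the symplectization, we can glue $W$ to $P$ to obtain a closed symplectic manifold. Proposition~\ref{divisor} gives a surface $D\subset P$ to which Theorem~\ref{main2} applies.

Now let $(W,\lambda)$ be a Liouville domain in $X$, and let $P$ be the closure of its complement. Extend $\lambda$ slightly past $\partial W$, and let $\beta$ be a cutoff function equal to $1$ near $W$. The form $\omega-d(\beta\lambda)$ vanishes on $W$, is cohomologous to $\omega$ on $X$, and represents $[\omega,\lambda]$ on $P$. Thus
\[
c_1(P)\cdot[\omega,\lambda]=c_1(X)\cdot[\omega]>0 .
\]
Since $W$ is exact it is minimal, and we again apply Proposition~\ref{divisor} and Theorem~\ref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
There is no class of square $-1$ in $\CP^2$, so any domain in $\CP^2$ is minimal.

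First suppose $Y\subset\R^4$. Orient $Y$ as the boundary of the bounded region it encloses, and let $\lambda$ be the given primitive near $Y$. It differs from a global primitive by a closed form, so $\int_Y\lambda\wedge\omega_{std}=\int\omega_{std}\wedge\omega_{std}>0$, where the second integral is over that region. Hence the convex side $W$ is the bounded region. It lies in a large ball, which is the complement of a line $D$ in a suitably scaled $\CP^2$. As $D\cdot D=1$ and $c_1(D)=3$, Theorem~\ref{main2} applies.

If $Y\subset\CP^2$, let $P$ be the concave side. The class $c_1(\CP^2)$ is a positive multiple of $[\omega]$, so $P$ is uniruled by \eqref{volume}. The result follows from Proposition~\ref{divisor} and Theorem~\ref{main2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
We use a theorem of Gompf \cite{Gompf}: a domain in a complex surface is smoothly isotopic to a Stein domain if its induced almost complex structure is homotopic to a Stein structure. The Stein structure on $W$ from Theorem~\ref{main1} is tamed by a form that is joined to $\omega_{std}$ through symplectic forms. So it is homotopic to the complex structure of $\C^2$, and Gompf's theorem gives the first statement. The second follows from the Mayer--Vietoris sequence for $S^4=W\cup_Y\overline{S^4\setminus W}$.

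If $Y=Y_1\#Y_2$, then by a theorem of Eliashberg \cite[Theorem~16.7]{CE} we can deform the Stein structure so that $W$ is obtained by attaching a $1$--handle to a Stein subdomain with boundary $Y_1\sqcup Y_2$. A connected Stein domain has connected boundary, so this subdomain has two components $W_1$ and $W_2$ with $\partial W_i=Y_i$. Now apply Gompf's theorem to each $W_i\subset\C^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Any two symplectic surfaces in $\CP^2$ have positive degree and so intersect. Hence $C$ is connected. It has $C\cdot C=d^2>0$ and $c_1(C)=3d>0$. Since its square is positive, $C$ has a standard tubular neighborhood with concave boundary. The closure $W$ of the complement of this neighborhood is a minimal strong filling, so by Theorem~\ref{main2} it can be deformed to a Stein filling.

In particular $W$ is built from handles of index at most two, and so $\pi_1(\partial W)\to\pi_1(W)$ is onto. The boundary is an oriented circle bundle over $C$, whose fiber is a meridian of $C$ and is central in $\pi_1(\partial W)$. Thus the meridian is central in $\pi_1(W)$. It also normally generates $\pi_1(W)$, because $\CP^2$ is simply connected. Therefore $\pi_1(W)$ is cyclic, and equals $H_1(\CP^2\setminus C)\cong\Z/d$.
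\end{proof}

\end{document}
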